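\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Ba}{{\mathcal B}}
\newcommand{\HA}{{\mathcal H}_A}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\finprf}{\unskip\null\hfill$\square$\vskip 0.3cm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{\sl Existence and non-existence of minimizing monopoles with a Higgs potential.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies minimizers of prescribed magnetic charge $k$ for the $SU(2)$ Yang--Mills--Higgs energy on $\R^3$ with Higgs coupling $\lambda>0$. No symmetry is assumed. For $\lambda=\infty$ the problem is solved completely: the 't~Hooft--Polyakov monopole is the unique minimizer of charge one, the infimum in charge $k$ is $|k|$ times its mass, and it is not attained if $|k|\ge2$. For finite $\lambda$, minimizers of charge $\pm1$ always exist, while a given charge $|k|\ge 2$ has no minimizer once $\lambda$ is large enough or small enough. The proofs combine Esteban's concentration-compactness argument for Skyrmions with a new sharp topological lower bound.
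\end{abstract}

\section{Introduction}

In Yang--Mills--Higgs theory one looks for fields on $\R^3$ of least energy among those carrying a given magnetic charge $k\in\Z$. The energy contains a coupling constant $\lambda\in[0,\infty]$, where $\lambda=\infty$ means that the Higgs field has unit length. For $\lambda=0$ the answer is classical: Bogomol'nyi's lower bound is attained in every charge \cite{B,PS,JT}. For $\lambda>0$ that bound is no longer sharp, and monopoles of the same sign are expected to repel. There should then be no minimizer for $|k|\ge2$, and the minimizer for $k=1$ should be the spherically symmetric solution of 't~Hooft and Polyakov \cite{tH,P}.

This picture is supported by numerical work \cite{KKT}. The symmetric solution is known to exist \cite{TFS}, and its mass was computed in \cite{KZ}. However, I know of no value $\lambda>0$ for which it has been proved to be a global minimizer, or for which some charge has been proved to have no minimizer. The closest results concern other models. For abelian vortices in the plane, Gustafson and Sigal \cite{GS} settled linear stability and Rivi\`ere \cite{R} treated minimizers at large coupling. Without a gauge field, the hedgehog is minimizing in a ball, by \cite{BCL} for harmonic maps and by \cite{IN} for the Ginzburg--Landau energy.

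Below I prove the whole picture for $\lambda=\infty$, and its existence and non-existence statements near both ends of the range of $\lambda$.

The compactness argument is the one Esteban used for Skyrmions in \cite{E} (see also \cite{L,LY}, and \cite{T} for monopoles with $\lambda=0$). One extracts weak limits one after another and stops when what is left carries no charge. The charges of the limits then add up, and their energies are controlled by lower semicontinuity, so the sequence never has to be cut into admissible pieces. For that reason the argument still works when $\lambda$ varies along the sequence and tends to $0$ or $\infty$.

As in \cite{E}, it must be supplied with energy bounds, and the main new ingredient is a sharp one for $\lambda=\infty$. It interpolates between Bogomol'nyi's inequality and the inequality of Brezis, Coron and Lieb \cite{BCL}. Antimonopoles are handled by the growing balls of Jerrard \cite{J} and Sandier \cite{S}, which here lose nothing in the constant.

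For finite $\lambda$ two questions remain open. My thresholds for non-existence depend on $k$ and leave out an intermediate range of $\lambda$. Also, I do not prove that the minimizers of charge one are spherically symmetric.

\section{Main theorems and auxiliary results.}

Identify $su(2)$ with $(\R^3,\times)$. For $u=(A,\Phi)$, with $A_1,A_2,A_3,\Phi\in H^1_{loc}(\R^3,\R^3)$, set
$$D_i\Phi=\partial_i\Phi+A_i\times\Phi,\quad F_{il}=\partial_iA_l-\partial_lA_i+A_i\times A_l,\quad B_i=-\tfrac12\epsilon_{ilp}F_{lp},$$
$$\E_\lambda(u)=\int_{\R^3}e\,dx,\qquad e=|B|^2+|D\Phi|^2+V,\qquad V=\tfrac\lambda4(1-|\Phi|^2)^2 .$$
For $\lambda=\infty$ we impose $|\Phi|=1$ a.e.\ and put $V=0$. Let $X_\lambda$ be the set of pairs of finite energy with $1-|\Phi|\in L^6$; the last condition is automatic if $\lambda>0$. Gauge transformations are of class $H^2_{loc}$. By Bianchi's identity the vector field $b_i=\Phi\cdot B_i$ satisfies $\dv b=q:=B_i\cdot D_i\Phi$. The charge
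$$d(u)=\frac1{4\pi}\int_{\R^3}q\,dx$$
is an integer (\cite{G}, or Lemma \ref{reg} below). We study
$$I_k(\lambda)=\inf\{\E_\lambda(u)\,;\ u\in X_\lambda,\ d(u)=k\}.$$
Since $e\ge 2|q|$, we have $I_k(\lambda)\ge8\pi|k|$. Replacing $\Phi$ by $-\Phi$ changes $k$ into $-k$, so it is enough to prove the theorems for $k\ge1$.

For $n=x/|x|$ and $A_i=-(1-K(|x|))\,n\times\partial_in$ one finds $Dn=K\,\nabla n$ and
\begin{equation}\label{rad}
\E_\infty(A,n)=8\pi\int_0^\infty\Big(K'^2+K^2+\frac{(1-K^2)^2}{2r^2}\Big)dr .
\end{equation}
The direct method gives a minimizer $K\in H^1(0,\infty)$ of (\ref{rad}) with $0\le K\le1=K(0)$. We fix it. The corresponding pair $u_*=(A_*,x/|x|)$ is the 't~Hooft--Polyakov monopole at infinite coupling, and we write $M=\E_\infty(u_*)$. Numerically $M\approx1.787\cdot8\pi$ \cite{KZ}. We only use that $M\le8\pi(1+2\log2)<24\pi$, which follows by testing (\ref{rad}) with $e^{-r}$.

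\begin{theorem}\label{T1}
For every $k\in\Z$, $I_k(\infty)=|k|\,M$. If $|k|\ge2$ this infimum is not attained. Up to translations and gauge transformations, $u_*$ is the only minimizer for $I_1(\infty)$.
\end{theorem}

\begin{theorem}\label{T2}
(i) For every $\lambda\in(0,\infty)$, $I_{\pm1}(\lambda)$ is attained. As $\lambda\to\infty$, $I_1(\lambda)\to M$, and the minimizers of charge one converge to $u_*$ weakly in $H^1_{loc}$, up to subsequences, translations and gauge transformations.

(ii) For every $k$ with $|k|\ge2$ there is $\lambda_k>1$ such that, if $0<\lambda<1/\lambda_k$ or $\lambda>\lambda_k$, then $I_k(\lambda)=|k|\,I_1(\lambda)$ and $I_k(\lambda)$ is not attained.
\end{theorem}

We shall use two propositions. The first is the counterpart of the argument of \cite{E}.

\begin{proposition}\label{split}
Let $\lambda_j\to\lambda$ in $[0,\infty]$, and let $u_j\in X_{\lambda_j}$ have charge $k\neq0$ and bounded energy. Along a subsequence there are $J\ge1$, points $y_j^1,\dots,y_j^J$ whose mutual distances tend to infinity, and $\bar u_i\in X_\lambda$ with charges $d_i\neq0$, such that $u_j(\cdot+y^i_j)\rightharpoonup\bar u_i$ in $H^1_{loc}$ after gauge transformations, and
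$$k=\sum_{i=1}^Jd_i,\qquad \sum_{i=1}^J\E_\lambda(\bar u_i)\le\liminf_j\E_{\lambda_j}(u_j).$$
\end{proposition}

\begin{proposition}\label{upper}
For all $\lambda\le\infty$, $I_k(\lambda)\le|k|M$. For $0<\lambda<\infty$, $I_{k+l}(\lambda)\le I_k(\lambda)+I_l(\lambda)$. Moreover, $I_1(\lambda)\le8\pi+4\pi\sqrt\lambda+O(\lambda)$ as $\lambda\to0$.
\end{proposition}

Closed balls are denoted by $\Ba(x,r)$, and $\Ba_r=\Ba(0,r)$. Two facts are quoted from Uhlenbeck \cite{U} (see also \cite{W}).
\begin{itemize}
\item[(U1)] If $r\int_{\Ba(x,r)}|B|^2$ is below a universal constant, there is a gauge on $\Ba(x,r)$, called a Coulomb gauge, in which $\dv A=0$ and $\|A\|_{H^1}\le C_r\|B\|_{L^2}$ on that ball.
\item[(U2)] A sequence of connections with curvatures bounded in $L^2(\R^3)$ has a subsequence which, after gauge transformations, converges weakly in $H^1_{loc}$.
\end{itemize}

\section{Proofs of the main results.}

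Let $\HA$ be the Hilbert space of fields $\xi$ with $\xi,D\xi\in L^2$. Let $\zeta_R$ be a smooth radial cutoff, equal to $1$ on $\Ba_R$ and to $0$ outside $\Ba_{2R}$, with $|\nabla\zeta_R|\le C/R$. Then
\begin{equation}\label{tail}
\int f\cdot\nabla\zeta_R\to0\quad\mbox{as }R\to\infty,\quad\mbox{if }f\in L^1+L^{3/2}\mbox{ near infinity.}
\end{equation}
For a unit field $n\in H^1_{loc}$ put $w_i(n)=\frac12\epsilon_{ilp}\,n\cdot(D_ln\times D_pn)$, so that $2|w(n)|\le|Dn|^2$. Expanding gives 't~Hooft's identity
\begin{equation}\label{tH}
n\cdot B+w(n)=w^0(n)-\curl(n\cdot A),
\end{equation}
where $w^0$ is $w$ computed with $A=0$. In a region where $n$ is continuous, the flux of (\ref{tH}) through almost every sphere is $4\pi$ times the degree of $n$ on it. If $n$ is continuous outside a finite set $P$, with local degrees $d_p$, then (see \cite{BCL})
\begin{equation}\label{dirac}
\dv\big(n\cdot B+w(n)\big)=4\pi\sum_{p\in P}d_p\,\delta_p .
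\end{equation}
Whenever $(A,n)\in X_\infty$ satisfies (\ref{dirac}), its charge is $\sum d_p$, by (\ref{tail}).

The next lemma locates the charge by regularizing the Higgs field, in the spirit of \cite{G,T}.

\begin{lemma}\label{reg}
Let $u\in X_\lambda$ with $\E_\lambda(u)\le E$, and let $\Psi$ minimize $\int|D\Psi|^2+|\Psi-\Phi|^2$ over $\Phi+\HA$. Then $\Psi\in H^2_{loc}$, $|\Psi|\le C(E)$ and $D\Psi\in L^2\cap L^4$. The set $Z=\{|\Psi|\le\frac12\}$ contains at most $N(E)$ points at mutual distances $\ge1$. The degree of $\nu=\Psi/|\Psi|$ on large spheres is $d(u)$.
\end{lemma}

\noindent{\bf Proof.} With $\xi=\Psi-\Phi$ we have $\|D\Psi\|_2^2+\|\xi\|_2^2\le E$ and $D_iD_i\Psi=\xi$. The inequalities of Kato and Sobolev give $\|1-|\Psi|\|_6\le C$. On any ball $U$ of a small radius depending only on $E$, in a Coulomb gauge,
$$\Delta\Psi=\xi-2A_i\times\partial_i\Psi-A_i\times(A_i\times\Psi).$$
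Let $\eta_U^2=\int_U|B|^2+|D\Psi|^2+|\xi|^2$. The right-hand side is bounded by $C\eta_U$ in $L^{3/2}$. Hence $\nabla\Psi$ is bounded by $C\eta_U$ in $L^3$ on a smaller ball, and so is the right-hand side in $L^2$. Thus $\|\nabla\Psi\|_{H^1}\le C\eta_U$ on the ball of half the radius.

Summing over a covering gives $D\Psi\in L^4$. Also $|\Psi|$ is bounded in $C^{1/2}(\R^3)$, so each point of $Z$ contributes a fixed amount to $\int(1-|\Psi|)^6$. This gives $N(E)$. Finally, $\nu\cdot B+w(\nu)-b\in L^1+L^{3/2}$ near infinity, and the last claim follows from (\ref{tail}) and (\ref{tH}). \finprf

\noindent{\bf Proof of Proposition \ref{split}.} Let $\Psi_j,Z_j$ be given by Lemma \ref{reg}. As $k\ne0$, we can pick $y_j^1\in Z_j$. Suppose $y_j^1,\dots,y_j^J$ have been chosen. If $Z_j$ does not stay at bounded distance from them, pass to a subsequence and pick $y_j^{J+1}\in Z_j$ whose distance to them tends to infinity. This stops after at most $N(E)$ steps, and then $Z_j\subset\bigcup_i\Ba(y_j^i,L)$ for some $L$.

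By (U2) we may assume that $u_j(\cdot+y_j^i)\rightharpoonup\bar u_i$ in suitable gauges. The curvatures and covariant derivatives converge weakly in $L^2$, and $\|1-|\Phi_j|\|_6$ is bounded. So $\bar u_i\in X_\lambda$, and the energy inequality follows from lower semicontinuity on large disjoint balls.

In the same gauges $\Psi_j(\cdot+y^i_j)$ is bounded in $H^2_{loc}$. It converges locally uniformly to the regularization of $\bar u_i$, since the latter is characterized by its equation. Hence, for large $j$, $d_i$ is the degree of $\Psi_j$ on $\partial\Ba(y_j^i,L+1)$. These degrees add up to $k$, because $\Psi_j$ does not vanish outside the balls. We discard the indices with $d_i=0$. \finprf

\begin{lemma}\label{profile}
The functions $\gamma=-K'/K$ and $h=(1-K^2)/r^2$ are well defined and positive on $(0,\infty)$. The function $\gamma$ is Lipschitz and increasing, and
\begin{equation}\label{ric}
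\gamma'+1-\gamma^2=h,\qquad 0<1-\gamma^2<h\le r^{-2}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} The Euler--Lagrange equation is $K''=(1-h)K$. It gives $0<K<1$ for $r>0$, the identity in (\ref{ric}), and
\begin{equation}\label{hh}
(r^4h')'=-2r^2\big[(1-K^2)h+K^2(1+\gamma^2)\big],\qquad (K^2\gamma')'=K^2h'.
\end{equation}
Since $K'\in L^2$, $r^4h'=-2r(1-K^2)-2r^2KK'$ tends to $0$ along a sequence $r\to0$. So $h'<0$, and $K$ is concave up to some radius and convex afterwards. As $K\le K(0)$ and $K(\infty)=0$, we get $\gamma\ge0$.

The function $K^2\gamma'$ is strictly decreasing. If it were somewhere nonpositive, $\gamma$ would become negative; hence $\gamma'>0$. If $\gamma$ reached $1$, then $\gamma'>\gamma^2-1$ would make it blow up at a finite radius. This proves (\ref{ric}). In particular $|K'|\le1$, so the bracket in (\ref{hh}) is bounded. Then $|h'|\le Cr$, and $h$ and $\gamma'$ are bounded. \finprf

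It follows that $u_*\in X_\infty$, and $d(u_*)=1$ by (\ref{dirac}).

\medskip
\noindent{\bf Proof of Proposition \ref{upper}.} Call a pair {\sl abelian at infinity} if outside some ball it is smooth, with $|\Phi|=1$ and $D\Phi=0$. Cutting off $K$ gives such pairs in $X_\infty$, of charge one, with energy close to $M$.

If $0<\lambda<\infty$, every $u\in X_\lambda$ can be approximated in energy by such pairs, with the same charge. Indeed, $\nu-\Phi$ and its covariant derivative are in $L^2$ near infinity, so we may first replace $\Phi$ by $\zeta_R\Phi+(1-\zeta_R)\nu$. Next replace $A$ by $A-(1-\zeta_{2R})\,\nu\times D\nu$. This makes $\nu$ parallel outside $\Ba_{4R}$. It changes the curvature only outside $\Ba_{2R}$, by $O(|B|+|D\nu|+|D\nu|^2)$, which is in $L^2$. So the energy and the integer $d$ converge as $R\to\infty$. Finally, a gauge transformation makes $\nu$ smooth near infinity. There $A=-\nu\times\nabla\nu+a\,\nu$, and we mollify the one-form $a$.

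Now take finitely many pairs $(A^i,\Phi^i)$, abelian outside balls $\Ba(y_i,R)$ with far apart centres. Outside its ball, $A^i$ is a connection on $\R\oplus L_i$, where $L_i=(\Phi^i)^\perp$ is a Hermitian line bundle with magnetic field $b^i$. Outside all the balls use $\R\oplus\bigotimes_i L_i$, whose field is $\sum b^i$. On $\Ba(y_i,2R)$ the product of the other factors is trivial, with a connection form $a^i$ that tends to $0$ in $H^1$ as the centres separate. There use $(A^i+a^i\nu^i,\Phi^i)$, where $\nu^i$ is a fixed smooth extension of $\Phi^i$ from the shell to the ball.

The pieces fit together on a bundle over $\R^3$, which is trivial. As the centres separate, the energy and the charge converge to the sums of those of the pieces. Since $X_\infty\subset X_\lambda$, this proves the first two claims.

For the last one, start from the solution of $B=D\Phi$ in \cite{PS}, given by the profile $K_0=r/\sinh r$ and the Higgs field $f_0\,x/r$, $f_0=\coth r-1/r$. Keep its connection. With $m=\sqrt\lambda$, replace $f_0$ by $f_0+\varphi$, where $\varphi=(1-f_0)(1-e^{-mr})$. The function $r(1-f_0)$ takes values in $[0,1]$, and its derivative decays exponentially. Therefore
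$$\E_\lambda-8\pi=4\pi\int_0^\infty\big[((r\varphi)')^2+2K_0^2\varphi^2\big]dr+\int V\le\big(2\pi m+O(m^2)\big)+2\pi m.$$
\finprf

The next three lemmas prepare the proof of Theorem \ref{T1}. For $(A,n)\in X_\infty$ write $w=w(n)$, and let $B^\perp$ be the part of $B$ orthogonal to $n$. For $0\le a\le1$,
\begin{equation}\label{key}
e-2aq=|b|^2+|B^\perp-aDn|^2+(1-a^2)|Dn|^2\ \ge\ |b|^2+2(1-a^2)|w| .
\end{equation}

\begin{lemma}\label{positive}
Let $u=(A,n)\in X_\infty$ satisfy $\dv(b+w)=4\pi\sum_{i=1}^k\delta_{p_i}$, where $k\ge1$ and the points need not be distinct. Then $\E_\infty(u)\ge kM$. Equality holds only if $k=1$ and $u$ is gauge equivalent to a translate of $u_*$.
\end{lemma}

\noindent{\bf Proof.} Let $r(x)=\min_i|x-p_i|$, evaluate $\gamma,\gamma',h$ at $r(x)$, and put $\chi(t)=\int_t^\infty(1-\gamma^2)$. Test the hypothesis with $\chi(r)$, and $\dv b=q$ with $1-\gamma$. This is allowed by the decay in (\ref{ric}), and gives
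$$\int(1-\gamma^2)(b+w)\cdot\nabla r=4\pi k\chi(0),\qquad\int(1-\gamma)q=\int\gamma'\,b\cdot\nabla r .$$
Together with (\ref{ric}), (\ref{key}) and $\int q=4\pi k$, we obtain
\begin{multline*}
\E_\infty(u)=8\pi k\big(1+\chi(0)\big)-\int h^2\,dx\\
+\int\Big(|b-h\nabla r|^2+|B^\perp-\gamma Dn|^2+(1-\gamma^2)\big(|Dn|^2-2w\cdot\nabla r\big)\Big)dx .
\end{multline*}
The three terms in the second line are nonnegative. They vanish for $u_*$, so
\begin{equation}\label{value}
M-8\pi=4\pi\int_0^\infty\big[2(1-\gamma^2)-t^2h^2\big]dt .
\end{equation}
Now $h(r)^2\le\sum_ih(|x-p_i|)^2$, with strict inequality if $k\ge2$. Hence $\E_\infty(u)\ge kM$, strictly if $k\ge2$.

Suppose that $k=1$, $p_1=0$ and equality holds. Then $b=h\,x/r$ and $B^\perp=\gamma Dn$. From $\gamma|Dn|^2=\dv b$ we get $|Dn|^2=2K^2/r^2$. The vanishing of the third term means that $D_rn=0$ and $D_{\tau_2}n=n\times D_{\tau_1}n$ for every direct orthonormal frame $(\tau_1,\tau_2,x/r)$.

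In local Coulomb gauges $u$ is smooth away from $0$. Indeed $B$ and $Dn$ are locally bounded there, and $u$ solves the Euler--Lagrange equations, because smooth compactly supported variations of $A$ and of the direction of $n$ do not change $\dv(b+w)$.

So the formulas $O\,x/r=n$ and $O\tau=(r/K)D_\tau n$, for $\tau\perp x$, define a gauge transformation on $\R^3\setminus\{0\}$. In the new gauge $n=x/r$ and $Dn=K\nabla n$, that is, $A=A_*+\alpha\,n$ for a real one-form $\alpha$. By (\ref{tH}), $\curl\alpha=0$, so a rotation about $n$ removes $\alpha$. The resulting transformation relates two connections in $H^1_{loc}(\R^3)$. Its derivative is therefore in $L^6_{loc}(\R^3)$, and then in $H^1_{loc}(\R^3)$. \finprf

It remains to deal with singularities of both signs, possibly infinitely many. The first step adapts the projection method of \cite{HKL,BZ}.

\begin{lemma}\label{dense}
If $(A,n)\in X_\infty$, there are unit fields $n_j$, each continuous outside a finite set, with $n_j-n\to0$ in $\HA$.
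\end{lemma}

\noindent{\bf Proof.} Let $\phi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For $|z|\le\frac18$ let $\Pi(y,z)$ be the unit vector in the direction of $y-\phi(|y|)z$. This map commutes with rotations, and $|\nabla\Pi|\le C/|y-z|$.

Suppose that $\Phi_j-n\to0$ in $\HA$. The measure of $Y_j=\{|\Phi_j|<\frac12\}$ then tends to $0$. Let $z$ be a random field with $|z|\le\frac18$, such that the law of $z(x)$ has a uniformly bounded density. Assume $|Dz|\le f$, where $f$ is deterministic and $\int_{Y_j}f^2\to0$. The expectation of
$$\int_{Y_j}\frac{|D\Phi_j|^2+|Dz|^2}{|\Phi_j-z|^2}$$
tends to $0$, while $\Pi(\Phi_j,z)=\Phi_j/|\Phi_j|$ outside $Y_j$. So $\Pi(\Phi_j,z_j)-n\to0$ in $\HA$ for suitable realizations $z_j$. We use this twice.

First take $\Phi_j=\zeta_jn+(1-\zeta_j)\nu$ and $z=\sum_\alpha\theta_\alpha O_\alpha z^\alpha$. Here $\theta_\alpha$ is a uniform partition of unity subordinate to balls on which (U1) applies, $O_\alpha$ are the Coulomb frames, and the $z^\alpha$ are independent and uniform in $\Ba_{1/8}$. By (U1), $\int_{Y_j}f^2\le C|Y_j|+C\int_{|x|>j/2}|B|^2\to0$. Hence we may assume that $n$ is continuous outside some $\Ba_R$.

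Next take $\Phi_j=\zeta_{2R}\,\tilde n_j+(1-\zeta_{2R})n$, where $\tilde n_j$ are mollifications of $n$, and let $z$ be constant and uniform in $\Ba_{1/8}$. Now $f=|A|$, and $Y_j\subset\Ba_{3R/2}$ for large $j$. By Sard's theorem, $\Phi_j^{-1}(z)$ is almost surely finite. \finprf

Call $(g,\beta)$ {\sl admissible on} $[0,s]$ if $g:[0,s]\to[0,1]$ is Lipschitz and nondecreasing, and $\beta$ is measurable with $0\le\beta\le1-g^2$. For $a\in[0,1]$ define
$${\mathcal L}_s(g,\beta)=4\pi\int_0^s\big[2\beta-t^2(\beta+g')^2\big]dt,\qquad\Lambda(s,a)=\sup_{g(s)=a}{\mathcal L}_s(g,\beta).$$
Clearly $0\le\Lambda(s,a)\le8\pi s$. By Lemma \ref{profile} the pair $(\gamma,1-\gamma^2)$ is admissible, so (\ref{value}) gives
\begin{equation}\label{limit}
\liminf_{s\to\infty}\Lambda(s,\gamma(s))\ge M-8\pi .
\end{equation}

\begin{lemma}\label{mono}
For each $a$, $\Lambda(s,a)/s$ is nonincreasing in $s$. Moreover, for every $s_0>0$ there is $c=c(s_0)>0$ such that $(\Lambda(s,a)-c)/s$ is nonnegative and nonincreasing on $[s_0,\infty)$ for all $a\in[0,1]$.
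\end{lemma}

\noindent{\bf Proof.} The second statement implies the first. Let $\tau=\min(1,s_0)$. The pair $\beta=\frac12(1-t/\tau)_+$, $g=(a-\beta)_+$ shows that $\Lambda(s,a)\ge2\pi\tau/3$ for $s\ge s_0$.

Let $s_0\le s<s'\le2s$, and let $(g,\beta)$ be nearly optimal for $\Lambda(s',a)$. Then $\int\beta\ge2\varepsilon$ with $\varepsilon=\tau/32$. Since $\int\beta\le\varepsilon+(\varepsilon^{-1}\int t^2\beta^2)^{1/2}$, we have $\int t^2\beta^2\ge\varepsilon^3$.

Put $\theta=s/s'$. The pair $(g(\cdot/\theta),\beta(\cdot/\theta))$ is admissible on $[0,s]$. Because $g'\ge0$,
$$\frac{\Lambda(s,a)}s\ge\frac{4\pi}{s'}\int_0^{s'}\big[2\beta-t^2(\theta\beta+g')^2\big]dt\ge\frac{{\mathcal L}_{s'}(g,\beta)}{s'}+\frac{4\pi\varepsilon^3(1-\theta^2)}{s'} .$$
As $(1-\theta^2)/s'\ge\frac12(1/s-1/s')$, we may take $c=2\pi\varepsilon^3$. \finprf

\noindent{\bf Proof of Theorem \ref{T1}.} Let $u=(A,n)\in X_\infty$ have charge $k\ge1$. Assume first that $n$ is continuous outside a finite set $P$. By (\ref{key}),
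$$G(\Omega,a)=\int_\Omega(e-2aq)\,dx$$
is a nonnegative measure in $\Omega$ for each $a\in[0,1]$.

For every $s>0$ we build a finite family of disjoint closed balls covering $P$. The charge $d$ of a ball is the sum of the degrees $d_p$ of the points it contains. For small $s$ take the balls $\Ba(p,d_p^+s)$, allowing radius zero. As $s$ increases, a ball of radius $r>ds$ or of charge $d\le0$ stays fixed. Any other ball grows about its centre with $r=ds$. When two balls meet, replace them by one ball containing both, whose radius is the sum of theirs, and repeat until the family is disjoint.

There are finitely many mergers, and $r\ge ds$ always holds. Hence the sum $\ell(s)$ of the radii is at least $ks$. For $c\ge0$ put
$$\Sigma_c(s)=\sum_{\Ba}\ \inf_{0\le a\le1}\Big[G(\Ba,a)-\frac{r(\Ba)}s\big(\Lambda(s,a)-c\big)\Big],$$
the sum being over the family at time $s$. We claim that $\Sigma_0$ is nondecreasing on $(0,\infty)$, and that $\Sigma_{c(s_0)}$ is nondecreasing on $[s_0,\infty)$.

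Mergers do not decrease these sums, because radii add and $G$ is a nonnegative measure. The term of a fixed ball is nondecreasing by Lemma \ref{mono}. Consider a ball $\Ba^t=\Ba(x,td)$ of charge $d\ge1$ which grows for $s<t<s'$, and let $Q(t)=\int_{\Ba^t}q$. For a.e.\ $t$ the flux of $b$ through $\partial\Ba^t$ is $Q$, and by (\ref{dirac}) that of $w$ is $4\pi d-Q$. Let $(g,\beta)$ be admissible on $[0,s']$. Using (\ref{key}), the Cauchy--Schwarz inequality and $d\,(1-g^2)\ge\beta$, we find
\begin{align*}
\partial_t\big[G(\Ba^t,g(t))\big]&=d\int_{\partial\Ba^t}(e-2gq)-2g'Q\\
&\ge\frac{Q^2}{4\pi t^2d}+2\beta(4\pi d-Q)-2g'Q\ \ge\ 4\pi d\,\big[2\beta-t^2(\beta+g')^2\big].
\end{align*}
Integrating from $s$ to $s'$,
$$G(\Ba^{s'},g(s'))-d\,{\mathcal L}_{s'}(g,\beta)\ge G(\Ba^s,g(s))-d\,\Lambda(s,g(s)).$$
Taking the infimum over $(g,\beta)$ shows that the term of this ball is nondecreasing too. This proves the claim.

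Since $\Sigma_0(s)\ge-8\pi\ell(s)\to0$ as $s\to0$, we have $\Sigma_0\ge0$. So with $c=c(s_0)$, $\Sigma_c(s)\ge c\,\ell(s_0)/s_0$ for $s\ge s_0$. Therefore, for all such $s$ and all $a$,
$$\E_\infty(u)-8\pi ka=G(\R^3,a)\ge c\,\frac{\ell(s_0)}{s_0}+k\big(\Lambda(s,a)-c\big).$$
Choose $a=\gamma(s)$ and let $s\to\infty$. By (\ref{limit}),
\begin{equation}\label{main}
\E_\infty(u)\ge kM+c(s_0)\Big(\frac{\ell(s_0)}{s_0}-k\Big)\ge kM\qquad\mbox{for all }s_0>0 .
\end{equation}
Lemma \ref{dense} extends the bound $\E_\infty\ge kM$ to all pairs of charge $k$ in $X_\infty$. With Proposition \ref{upper} we get $I_k(\infty)=kM$.

Now let $(A,n)$ be a minimizer, and let $n_j$ be given by Lemma \ref{dense}. Choose $s_j\to0$ so slowly that $\E_\infty(A,n_j)-kM<c(s_j)$ for large $j$. By (\ref{main}), the balls built for $n_j$ at time $s_j$ have total radius less than $(k+1)s_j$. Their positive charges thus add up to at most $k$, so no ball has negative charge. Let $x_j^1,\dots,x_j^k$ be the centres, repeated according to the charges. We may assume that each $x^i_j$ converges or tends to infinity.

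Fix $\zeta\in C_c^\infty(\R^3)$. The image $N_j\subset\R$ of the balls under $\zeta$ has measure tending to $0$. Put $\psi_j(x)=\int_0^{\zeta(x)}{\bf 1}_{\R\setminus N_j}(t)\,dt$. This function is constant on each ball and is supported in the support of $\zeta$. It tends to $\zeta$ uniformly, and by the coarea formula $\nabla\psi_j\to\nabla\zeta$ boundedly and in measure. By (\ref{dirac}),
$$-\int\big(n_j\cdot B+w(n_j)\big)\cdot\nabla\psi_j=4\pi\sum_{i=1}^k\psi_j(x_j^i).$$
The field in parentheses converges to $b+w$ in $L^1_{loc}$. Hence $\dv(b+w)$ is $4\pi$ times a finite sum of unit Dirac masses, and their number is the charge $k$. Lemma \ref{positive} ends the proof. \finprf

\noindent{\bf Proof of Theorem \ref{T2}.} Apply Proposition \ref{split} to a minimizing sequence for $I_1(\lambda)$. If $J\ge2$, then $\sum|d_i|\ge3$, and so $24\pi\le I_1(\lambda)\le M$, which is false. Hence $J=1$ and $\bar u_1$ is a minimizer. Applied to minimizers with $\lambda_j\to\infty$, the same proposition gives one limit, of charge one and energy at most $M$. By Theorem \ref{T1} it is $u_*$, up to symmetries. This proves (i).

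For (ii), let $u$ be a minimizer with $0<\lambda<\infty$. Then $\rho:=|\Phi|\le1$, since otherwise $\Phi/\max(1,\rho)$ would have less energy and, by (\ref{tail}), the same charge. Moreover, $u$ solves
\begin{equation}\label{EL}
D_iF_{il}=\Phi\times D_l\Phi,\qquad D_iD_i\Phi=-\tfrac\lambda2(1-\rho^2)\Phi,
\end{equation}
and is smooth in Coulomb gauges. Put $e'=|D\Phi|^2+V$ and
$$S_{il}=2D_i\Phi\cdot D_l\Phi-\delta_{il}e',\qquad T_{il}=\delta_{il}|B|^2-2B_i\cdot B_l+S_{il}.$$
By (\ref{EL}), $|\dv S|\le C|B||D\Phi|$ and $\dv T=0$. We need a small-energy estimate which is uniform in $\lambda$. Its proof follows Chen and Struwe \cite{CS}.

\begin{lemma}\label{eps}
There are $\varepsilon_0,C>0$, independent of $\lambda$, such that $\varepsilon:=\int_{\Ba(x,4)}e\le\varepsilon_0$ implies $e(x)\le C\varepsilon$.
\end{lemma}

\noindent{\bf Proof.} Take $x=0$ and a Coulomb gauge on $\Ba_4$. Then $|\Delta A|\le C(|A||\nabla A|+|A|^3+|D\Phi|)$. Two elliptic estimates, as in Lemma \ref{reg}, bound $A$ in $H^2(\Ba_3)$ and $B$ in $L^6(\Ba_3)$ by $C\sqrt\varepsilon$.

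For $y\in\Ba_2$ and $s\le1$ let $\Theta(s)=s^{-1}\int_{\Ba(y,s)}e'$. Integrating $\partial_i(S_{il}(x_l-y_l))$ over $\Ba(y,s)$ and using $S_{ii}\le-e'$, we get
$$\Theta'\ge-Cs^{-1}\int_{\Ba(y,s)}|B||D\Phi|\ge-C\sqrt{\varepsilon\Theta}.$$
Hence $\Theta\le C\varepsilon$. Next, with $\tau=\lambda(1-\rho^2)$, (\ref{EL}) yields
$$\Delta e'\ge\tfrac12\tau^2\rho^2-2\tau|D\Phi|^2-C(1+|B|)|D\Phi|^2\ge-C(1+|B|+e')\,e' .$$
In the last step we complete the square if $\rho^2\ge\frac12$, and use $\tau\le8V$ otherwise.

Let $y$ maximize $(2-|y|)^2e'(y)$ on $\Ba_2$, and let $s=\min\{1-|y|/2,\ e'(y)^{-1/2}\}$. On $\Ba(y,s)$ we have $e'\le4s^{-2}$, so Moser's estimate gives $s^2e'(y)\le C\Theta(s)\le C\varepsilon$. For small $\varepsilon$ this forces $s=1-|y|/2$, whence $e'\le C\varepsilon$ on $\Ba_1$. Then $\|\Delta A\|_{L^6(\Ba_1)}\le C\sqrt\varepsilon$, which bounds $|B(0)|$. \finprf

Fix $k\ge2$. Suppose that $u_j$ is a minimizer for $I_k(\lambda_j)$, where $\lambda_j\to\infty$ or $\lambda_j\to0$, and apply Proposition \ref{split}.

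If $\lambda_j\to\infty$, then $\sum\E_\infty(\bar u_i)\le kM$, and Theorem \ref{T1} forces $d_i=1$ for all $i$. If $\lambda_j\to0$, then $8\pi\sum|d_i|\le\sum\E_0(\bar u_i)\le8\pi k$, so all $d_i$ are positive. In both cases $\E_{\lambda_j}(u_j)$ converges to the sum of the energies of the limits. So $B$ and $D\Phi$ converge strongly in $L^2_{loc}$ near each $y^i_j$. With $r(x)=\min_i|x-y_j^i|$, it follows that
\begin{equation}\label{tight}
\lim_{L\to\infty}\limsup_{j\to\infty}\Big(\int_{r>L}e_j+\sum_i\Big|\int_{\Ba(y_j^i,L)}q_j-4\pi d_i\Big|\Big)=0 .
\end{equation}

From now on we omit the index $j$. Let $m=\min(1,\sqrt\lambda)$ and $R=\min_{i\ne l}|y^i-y^l|$. We claim that
\begin{equation}\label{far}
J=k,\qquad d_i=1,\qquad mR\to\infty,\qquad\int V\le Cm .
\end{equation}
Only the case $\lambda\to0$ needs proof. Put $v=\frac12(1-\rho^2)$ and $\kappa(t)=(1-e^{-t})/t$, $\kappa(0)=1$. Then
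\begin{align*}
\E_\lambda(u)-8\pi k&=\int|B-D\Phi|^2+V\ \ge\int|b+\nabla v|^2+m^2v^2\\
&\ge\frac m{4\pi}\iint\kappa(m|x-y|)\,q(x)q(y)\,dx\,dy .
\end{align*}
For the last step, use the Fourier transform and
$$|\xi|^{-2}\big|\hat q-|\xi|^2\hat v\big|^2+m^2|\hat v|^2\ge\big(|\xi|^{-2}-(|\xi|^2+m^2)^{-1}\big)|\hat q|^2 .$$
By Proposition \ref{upper}, $\E_\lambda(u)-8\pi k\le4\pi km+O(m^2)$. This bounds $\int V$ and, with (\ref{tight}), gives
$$\sum_{i,l}d_id_l\,\kappa(m|y^i-y^l|)\le\sum_id_i+o(1).$$
As $\kappa>0$ and $d_i\ge1$, (\ref{far}) follows.

We now show that such well separated monopoles cannot be in equilibrium. Fix a small $\eta>0$. For $L$ and then $j$ large, (\ref{tight}) and Lemma \ref{eps} give $|B|+|D\Phi|\le\eta$ on $\{r\ge L\}$. Sobolev's inequality holds on $\{r\ge L\}$ with a universal constant once $R>4L$. Applying it to $\sigma=1-\rho$ and using $|\nabla\sigma|\le\eta$, we may also assume $\sigma\le\eta$ there.

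On this set let $n=\Phi/\rho$ and $\omega=|Dn|^2+|B^\perp|^2$. Let $\zeta$ be bounded, Lipschitz and zero on $\{r\le L\}$. Testing the first equation in (\ref{EL}) with $\zeta^2\,\Phi\times D\Phi$ gives
$$\int\zeta^2\big(|\Phi\times D\Phi|^2+|\Phi\times B|^2\big)\le\int\zeta^2\,|F_{il}\cdot(D_i\Phi\times D_l\Phi)|+C\int|\zeta||\nabla\zeta|\,\omega .$$
The cubic term is at most $C(|B||Dn|^2+|\nabla\rho||B^\perp||Dn|)\le C\eta\,\omega$. Hence $\int\zeta^2\omega\le C\int|\nabla\zeta|^2\omega$. Take for $\zeta$ truncations of $e^{c_1r}$, with $c_1$ small, cut off between $r=L$ and $r=L+1$. This gives
\begin{equation}\label{dec1}
\int_{r>L+1}e^{2c_1r}\omega\le C .
\end{equation}

Similarly, $-\Delta\sigma+\frac\lambda2\rho(1+\rho)\sigma=\rho|Dn|^2$ implies
$$\int\zeta^2\big(|\nabla\sigma|^2+\lambda\sigma^2\big)\le C\int|\nabla\zeta|^2\sigma^2+C\int\zeta^2\omega .$$
Take truncations of $e^{c_2mr}$, with $c_2\le c_1/2$ small, cut off between $mr=L+1$ and $mr=L+2$. Since $m^2\int\sigma^2\le4\int V\le Cm$, we obtain
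$$\int_{mr>L+2}e^{2c_2mr}\big(|\nabla\sigma|^2+V\big)\le Cm+Ce^{-c_1/m}\le Cm.$$
As $mR\to\infty$, for every $t>0$ we conclude that
\begin{equation}\label{dec2}
R\int_{r>tR}\big(|B^\perp|^2+|D\Phi|^2+V\big)\to0 .
\end{equation}

We may assume that $|y^1-y^2|=R$, and that each $(y^i-y^1)/R$ converges or tends to infinity. Let $z_1,\dots,z_N$ be the finite limits. They are distinct, and $N\ge2$. Put $b^R(x)=R^2b(y^1+Rx)$.

By (\ref{EL}), $|\dv b|+|\curl b|\le Ce$. So $\dv b^R$ and $\curl b^R$ are bounded in $L^1$, and by (\ref{tight}) $\dv b^R$ converges vaguely to $4\pi\sum\delta_{z_i}$. Any vague limit of $\curl b^R$ is a divergence-free measure carried by the points $z_i$, hence zero. Since $b\in L^2$, it is given by the Coulomb and Biot--Savart integrals of its divergence and curl. Therefore
$$b^R\to H:=\sum_{i=1}^N\frac{x-z_i}{|x-z_i|^3}\qquad\mbox{in }L^1_{loc}(\R^3).$$

Let $\Omega=\R^3\setminus\{z_1,\dots,z_N\}$. Because $\|\sigma\|_6\le C$, the rescalings of $n\cdot B=b/\rho$ also tend to $H$ in $L^1_{loc}(\Omega)$. The divergence and curl of $n\cdot B$ are bounded by $C\omega$, so after rescaling they tend to $0$ in $L^2_{loc}(\Omega)$, by (\ref{dec1}). Interior elliptic estimates then give convergence in $L^2_{loc}(\Omega)$. With (\ref{dec2}),
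$$R^4\,T(y^1+R\,\cdot)\to|H|^2\,{\rm Id}-2H\otimes H\qquad\mbox{in }L^1_{loc}(\Omega).$$

Since $\dv T=0$ in all of $\R^3$, the limit has zero flux through small spheres around each $z_i$. This is the force balance familiar from Ginzburg--Landau vortices \cite{BBH}. Computing the flux gives
$$\sum_{l\ne i}\frac{z_i-z_l}{|z_i-z_l|^3}=0,\qquad i=1,\dots,N .$$
Taking the scalar product with $z_i$ and summing, we get $\sum_{i<l}|z_i-z_l|^{-1}=0$, which is absurd. So $I_k(\lambda)$ is not attained when $\lambda$ is large enough or small enough.

Finally, choose $\lambda_k$ so that, for $\lambda<1/\lambda_k$ or $\lambda>\lambda_k$, no $I_d(\lambda)$ with $2\le|d|\le3k$ is attained. For such a $\lambda$, apply Proposition \ref{split} to a minimizing sequence for $I_k(\lambda)$. By Proposition \ref{upper},
$$\sum_i\E_\lambda(\bar u_i)\le I_k(\lambda)\le\sum_iI_{d_i}(\lambda),$$
so every $\bar u_i$ is a minimizer. Also $8\pi|d_i|\le kM<24\pi k$. Hence $d_i=\pm1$ for all $i$, and $I_k(\lambda)=J\,I_1(\lambda)\ge k\,I_1(\lambda)$. The reverse inequality is in Proposition \ref{upper}. \finprf

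\end{document}
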